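\documentclass{amsart}
\usepackage{amssymb}

\newcounter{plm}
\newtheorem{thm}[plm]{Theorem}
\newtheorem{lem}[plm]{Lemma}
\newtheorem{prop}[plm]{Proposition}
\newtheorem{cor}[plm]{Corollary}
\theoremstyle{definition}
\newtheorem{notn}[plm]{Notation}
\newtheorem{rem}[plm]{Remark}
\newtheorem{ex}[plm]{Example}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\eps{\varepsilon}
\def\re{\operatorname{Re}}
\def\sgn{\operatorname{sgn}}

\begin{document}

\title{A Natural Boundary for Zeta Functions of Binary Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far the series $\sum|F(x,y)|^{-s}$ can be continued when $F$ is a squarefree integral binary form of degree at least three without rational zeros: to the whole plane if all real roots of $F$ are quadratic, and exactly to $\re s>0$ otherwise. One consequence is a polynomial in two variables with integer coefficients, tending to infinity on $\R^2$, whose Dirichlet series has a natural boundary.
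\end{abstract}
\maketitle

Fix a form $F\in\Z[x,y]$ of degree $d\ge3$ that has no repeated factor and no linear factor over $\Q$. Write $\alpha_1,\ldots,\alpha_r$ for the real roots of $F(x,1)$, and put
\[
\zeta_F(s)=\sum_{(x,y)\in\Z^2\setminus0}|F(x,y)|^{-s}.
\]
For a polynomial $P$ that is positive and tends to infinity on $[1,\infty)^n$, put $Z_P(s)=\sum P(m)^{-s}$, where $m$ runs through $\Z_{\ge1}^n$.

A classical theorem of Mellin \cite{Me} continues $Z_P$ meromorphically to $\C$ when $P$ has positive coefficients. The hypothesis was relaxed by Mahler \cite{Ma1}, by Sargos \cite{Sa} and, with the help of $b$-functions, by Lichtin \cite{Li}. Essouabri \cite{Es} requires essentially only that the complex zeros of $P$ keep a positive distance from the real domain of summation. For integrals no condition on the complex zeros is needed \cite{Be}. This leaves the question whether the series of every such integer polynomial can be continued.

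The first case out of reach of these theorems is that of a binary form with a real root. For irreducible $F$, Mahler's count of the solutions of $|F|\le X$ in \cite{Ma2} continues $\zeta_F$ to $\re s>1/(d-1)$. The nearest work on what lies further left concerns a different series, $\sum(\{n\alpha\}-\frac12)n^{-s}$. Hecke \cite{He2} continued it to $\C$ for quadratic $\alpha$. Hardy and Littlewood \cite{HL} found natural boundaries for very well approximable $\alpha$, and expected them for all non-quadratic $\alpha$.

Here we find the exact domain of $\zeta_F$, and we answer the question on $Z_P$ in the negative in every dimension $n\ge2$. By Roth's theorem the $\alpha_j$ are not very well approximable, and it is unknown whether the non-quadratic ones have bounded partial quotients. The proof therefore treats both possibilities. It must also exclude cancellation between different roots. We use Hecke's integral formula \cite{He1} and the method of right limits, which goes back to Szeg\H o \cite{Sz} and Agmon \cite{Ag} and was developed by Breuer and Simon \cite{BS}.

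Some specific forms are discussed in the last section.

\section{Description of the continuation}

We first continue $\zeta_F$ to the right half-plane. The construction isolates the series that is responsible for the boundary.

One classical fact will be used several times. If $\Lambda\subset\R^2$ is a lattice and $\omega\in C^\infty(S^1)$, then
\begin{equation}\label{smooth}
(z-1)\sum_{v\in\Lambda\setminus0}\omega(v/|v|)\,|v|^{-2z}
\end{equation}
extends to an entire function of $z$, which depends linearly and continuously on $\omega$. To see this, cut the summand off near the origin and apply Poisson summation. The zero frequency has at most a simple pole at $z=1$, and integration by parts shows that the other frequencies have an entire sum.

\begin{notn}
For $v=(u,w)$ with $uw\ne0$ put
\[
\ell(v)=\log|uw|,\qquad t(v)=\tfrac12\log|w/u|.
\]
These are coordinates on each open quadrant, and $du\,dw=e^\ell d\ell\,dt$. Sums involving $\ell$ or $t$ omit the vectors on the axes. The map $g_\tau(u,w)=(e^\tau u,e^{-\tau}w)$ preserves $\ell$, lowers $t$ by $\tau$, and satisfies
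\begin{equation}\label{norm}
|g_\tau v|^2=2e^{\ell(v)}\cosh\bigl(2\tau-2t(v)\bigr).
\end{equation}
Let $\mathcal X$ be the space of lattices of covolume one in $\R^2$. For $\Lambda\in\mathcal X$ let $Y(\Lambda)$ be the maximum of $1$ and the numbers $|v|^{-2}$, $v\in\Lambda\setminus0$.

Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. The transform $\tilde\chi(z)=\int\chi(x)e^{-zx}dx$ extends to $\C$, with one simple pole at $0$. Fix also $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$ and $\sum_{k\in\Z}\rho(x-k)=1$. The letter $C$ denotes varying positive constants.
\end{notn}

To the root $\alpha_j$ we attach the coordinates $u=\kappa_j(x-\alpha_jy)$ and $w=y/\kappa_j$, where $\kappa_j>0$ is given by $\kappa_j^{2-d}=|F_x(\alpha_j,1)|$. They turn $\Z^2$ into a lattice $\Lambda_j\in\mathcal X$, and
\begin{equation}\label{local}
|F|=|u|\,|w|^{d-1}|R_j(u/w)|=e^{d\ell/2+(d-2)t}\,|R_j(\pm e^{-2t})|,
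\end{equation}
where $R_j$ is a real polynomial with $R_j(0)=1$. Every nonzero vector of $\Lambda_j$ has $u\neq0$. If it also has $w\ne0$, then
\begin{equation}\label{lower}
\ell/2+t=\log|w|\ge-C.
\end{equation}
For these vectors Roth's theorem \cite{Ro} gives $|uw|\ge C_\eps^{-1}|w|^{-\eps}$ for every $\eps>0$. Since $|g_\tau v|\le1$ implies $|w|\le e^\tau$, it follows from \eqref{norm} that
\begin{equation}\label{roth}
Y(g_\tau\Lambda_j)\le C_\eps e^{\eps\tau}\qquad(\tau\ge0,\ \eps>0).
\end{equation}

We compare lattice sums with integrals by means of $\Sigma_\Lambda=\Sigma^-_\Lambda+\Sigma^+_\Lambda$, where
\begin{align*}
\Sigma^-_\Lambda(\varphi)&=\sum_{v\in\Lambda}(1-\chi(\ell))\,e^{-\ell}\varphi,\\
\Sigma^+_\Lambda(\varphi)&=\sum_{v\in\Lambda}\chi(\ell)\,e^{-\ell}\varphi-\int\chi(\ell)\,e^{-\ell}\varphi\,du\,dw .
\end{align*}
Let $\|\varphi\|_M$ be the $C^M$-norm of $\varphi$ in the coordinates $(\ell,t)$, taken over all four quadrants.

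\begin{lem}\label{box}
Let $\varphi$ be smooth and supported in the box $|\ell-k|\le B$, $|t-\tau|\le B$. Let $\Lambda\in\mathcal X$ and $Y=Y(g_\tau\Lambda)$. For every integer $M\ge1$,
\[
|\Sigma^+_\Lambda(\varphi)|\le C\|\varphi\|_{M+2}\,(Ye^{-k})^{M/2},\qquad
|\Sigma_\Lambda(\varphi)|\le C\|\varphi\|_{M+2}\,Y^{M+1}e^{-M|k|/2},
\]
where $C$ depends only on $B$ and $M$.
\end{lem}

\begin{proof}
The disc of radius $R$ about the origin contains at most $C(R^2+R\sqrt Y)$ nonzero points of $g_\tau\Lambda$, and none if $R\sqrt Y<1$. The same holds for the dual lattice, which is a rotation of $g_\tau\Lambda$.

The term $\Sigma^+_\Lambda(\varphi)$ vanishes unless $k\ge-B$. The function $\Phi(v)=e^{-\ell(v)}(\chi(\ell)\varphi)(e^{k/2}g_{-\tau}v)$ is supported in a fixed compact set off the axes. Poisson summation gives
\[
\Sigma^+_\Lambda(\varphi)=\sum_{v\in(g_\tau\Lambda)^*\setminus0}\widehat\Phi(e^{k/2}v),
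\qquad|\widehat\Phi(v)|\le C\|\varphi\|_{M+2}(1+|v|)^{-M-2}.
\]
Put $\xi=(Ye^{-k})^{1/2}$. For $i\ge0$, at most $C4^i\xi$ of the terms have $e^{k/2}|v|\le2^i$, and none do if $2^i\xi<1$. The sum is therefore at most $C\|\varphi\|_{M+2}\,\xi\min(1,\xi^M)$, which proves the first bound.

The map $g_\tau$ takes the box into a disc of radius $Ce^{k/2}$. Hence $\Sigma^-_\Lambda(\varphi)=0$ unless $-\log Y-C\le k\le C$. In that range $|\Sigma^-_\Lambda(\varphi)|\le CY\|\varphi\|_0$. The second bound follows.
\end{proof}

For $\varphi$ without compact support we define $\Sigma_\Lambda(\varphi)$ through the partition of unity $\rho(\ell-k)\rho(t-n)$, $k,n\in\Z$. We abbreviate $\Sigma_{\Lambda_j}$ to $\Sigma_j$. Suppose that $\varphi$ vanishes for $t\le0$ and that, for some $B$ and some $\delta>0$, it is $O(e^{B|\ell|-\delta t})$ together with all its derivatives. Then the series defining $\Sigma_j(\varphi)$ converges absolutely: take $M>2B$ in Lemma \ref{box} and $\eps<\delta/(M+1)$ in \eqref{roth}. The convergence is locally uniform in holomorphic families of such $\varphi$.

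In particular, let $\phi$ depend only on $t$ and on the quadrant. Assume that it vanishes for $t\le0$ and is $O(e^{-\delta t})$ together with all its derivatives. For $\re z>1$ we have
\begin{equation}\label{cont}
\sum_{v\in\Lambda_j}e^{-z\ell}\phi=\Sigma_j\bigl(e^{(1-z)\ell}\phi\bigr)+\tilde\chi(z-1)\sum_{\text{quadrants}}\int\phi\,dt .
\end{equation}
Applying this to a positive majorant shows that the left side converges absolutely. The right side is holomorphic for all $z\ne1$.

Choose $t_0\ge0$ so large that the sectors $t\ge t_0$ of different roots meet only at the origin, and that $R_j(u/w)\ge\frac12$ on the $j$-th sector. Let $\chi_j=\chi(t-t_0)$ in the $j$-th coordinates. It extends smoothly to $\R^2\setminus0$. The function $(1-\sum_j\chi_j)|F|^{-s}$ is covered by \eqref{smooth}, with $z=ds/2$. By \eqref{local}, each $\chi_j|F|^{-s}$ is covered by \eqref{cont} when $\re s>0$.

Thus $\zeta_F$ converges for $\re s>2/d$, and $(s-2/d)\zeta_F(s)$ is holomorphic for $\re s>0$. Whether one can go further is decided as follows.

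\begin{thm}\label{main}
\begin{enumerate}
\item If every real root of $F(x,1)$ is a quadratic irrational, then $\zeta_F$ extends meromorphically to $\C$.
\item Otherwise the line $\re s=0$ is a natural boundary: $\zeta_F$ has no meromorphic extension to a neighborhood of any point of this line.
\end{enumerate}
In particular, for irreducible $F$ the function $\zeta_F$ is meromorphic on $\C$ if and only if $F$ is definite.
\end{thm}

\begin{cor}\label{mellin}
For $n\ge2$ let
\[
P=\bigl((x_1^4-2x_2^4)^2+x_1^2+x_2^2\bigr)\,x_3\cdots x_n .
\]
Then $Z_P$ extends meromorphically to $\re s>0$ and has the natural boundary $\re s=0$.
\end{cor}

The number of variables is best possible, since for $n=1$ the binomial expansion reduces $Z_P$ to Riemann's zeta function.

\section{Proof of the theorem}

For $i\ge0$ put
\[
D_j^i(z,\sigma)=\sum_{v\in\Lambda_j}\sgn(uw)^i\,e^{-z\ell-\sigma t}\chi_j,\qquad D_j=D_j^0 .
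\]
By \eqref{cont} these functions are holomorphic for $z\ne1$, $\re\sigma>0$. Expand $R_j(\xi)^{-s}=\sum_{i<K}a_{ji}(s)\xi^i+O(\xi^K)$, where the $a_{ji}$ are polynomials and $a_{j0}=1$. Applying \eqref{cont} to the remainder, we find that
\begin{equation}\label{taylor}
\zeta_F(s)-\sum_{j=1}^r\sum_{i<K}a_{ji}(s)\,D^i_j\bigl(ds/2,\,(d-2)s+2i\bigr)
\end{equation}
is meromorphic for $\re s>-2K/(d-2)$.

\medskip
\noindent{\bf Proof of part (1).}
Repl\-ac\-ing $w$ by $w+au$ preserves the covolume and the shape of \eqref{local}. For this part only, we choose $a$ so that $w$ is proportional to $x-\alpha_j'y$, where $\alpha_j'$ is the conjugate of $\alpha_j$. A totally positive unit $e^T>1$ that preserves $\Z+\alpha_j\Z$ then gives $g_T\Lambda_j=\Lambda_j$. So \eqref{roth} and \eqref{taylor} remain true, and
\[
(1-e^{-\sigma T})D^i_j(z,\sigma)=\sum_{v\in\Lambda_j}\sgn(uw)^ie^{-z\ell-\sigma t}\bigl(\chi(t-t_0)-\chi(t-t_0-T)\bigr).
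\]
The last factor has compact support in $t$. By \eqref{cont} the right side becomes entire on $\C^2$ after multiplication by $z-1$. Now let $K\to\infty$ in \eqref{taylor}. \qed

\medskip
Part (2) begins with a functional equation. Set
\[
G(z,\sigma)=\pi^{-z}\,\Gamma\Bigl(\frac z2-\frac\sigma4\Bigr)\Gamma\Bigl(\frac z2+\frac\sigma4\Bigr),
\qquad c=\frac d{2(d-2)}>\frac12 .
\]
If $\sigma=(d-2)s$, then $ds/2=c\sigma$.

\begin{lem}\label{fe}
The function $G(c\sigma,\sigma)D_j(c\sigma,\sigma)-G(1-c\sigma,\sigma)D_j(1-c\sigma,\sigma)$ extends meromorphically to all $\sigma\in\C$.
\end{lem}

\begin{proof}
Let $E(\Lambda,z)=\pi^{-z}\Gamma(z)\sum_{v\ne0}|v|^{-2z}$ be the completed Epstein zeta function of $\Lambda\in\mathcal X$. The classical formula
\[
E(\Lambda,z)=-\frac1z-\frac1{1-z}+\int_1^\infty\sum_{v\ne0}e^{-\pi y|v|^2}(y^z+y^{1-z})\frac{dy}y
\]
shows that $E$ is invariant under $z\mapsto1-z$. It also shows that $E$ is bounded by a power of $Y(\Lambda)$, locally uniformly for $z\ne0,1$. By \eqref{roth},
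\[
H(z,\sigma)=4\int_0^\infty E(g_\tau\Lambda_j,z)e^{-\sigma\tau}d\tau
\]
is therefore holomorphic for $z\ne0,1$ and $\re\sigma>0$, and $H(z,\sigma)=H(1-z,\sigma)$.

For $|\re\sigma|<2\re z$, equation \eqref{norm} and the beta integral give Hecke's formula
\[
4\pi^{-z}\Gamma(z)\int_{\R}|g_\tau v|^{-2z}e^{-\sigma\tau}d\tau=G(z,\sigma)\,e^{-z\ell-\sigma t}.
\]
Split this integral at $\tau=0$ and substitute $y=e^{-4|\tau|}$. If in addition $\re z>1$ and $\re\sigma>0$, we obtain $GD_j-H=\pi^{-z}\Gamma(z)\sum_{v\in\Lambda_j\setminus0}K(v)$, where
\begin{align*}
K(v)={}&\chi_j\int_0^1y^{z/2-\sigma/4-1}(yu^2+w^2)^{-z}dy\\
&-(1-\chi_j)\int_0^1y^{z/2+\sigma/4-1}(u^2+yw^2)^{-z}dy .
\end{align*}
We have $w\ne0$ on the support of $\chi_j$, and $u\ne0$ on that of $1-\chi_j$. So $K$ is smooth on $\R^2\setminus0$ and homogeneous of degree $-2z$. Taylor expansion at $y=0$ shows that $K/G$ is an entire function of $(z,\sigma)$ with values in $C^\infty(S^1)$. By \eqref{smooth},
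\[
GD_j=H+\frac{\Gamma(z)\,G(z,\sigma)}{z-1}\,J(z,\sigma)
\]
with $J$ entire. Neither of the lines $z=c\sigma$ and $z=1-c\sigma$ lies in the polar set of the last term. Restrict to these lines and subtract.
\end{proof}

The summand of $D_j(1-c\sigma,\sigma)$ is $e^{-\ell}e^{-\sigma p}\chi_j$, where
\begin{equation}\label{pos}
p=t-c\ell=(\tfrac12-c)\log|w|-(\tfrac12+c)\log|u| .
\end{equation}
We think of $v$ as a point mass of weight $e^{-\ell(v)}$ at the position $p(v)$. For $\psi\in C_c^\infty(\R)$ put
\begin{equation}\label{theta}
\Theta_\psi(\Lambda)=\sum_{k\in\Z}\Sigma_\Lambda\bigl(\rho(\ell-k)\psi(p)\bigr),
\qquad f_\psi(\tau)=\sum_{j=1}^r\Theta_\psi(g_\tau\Lambda_j).
\end{equation}
The $k$-th test function is supported in a box of fixed size centered at $(k,ck)$. For $\Lambda=g_\tau\Lambda_j$ the series converges: for $k\to\infty$ by Lemma \ref{box} and \eqref{roth}, and for $k\to-\infty$ because its terms vanish by \eqref{lower}. Since $p(g_\tau v)=p(v)-\tau$, we have $f_\psi(\tau)=\sum_j\Sigma_j(\psi(p-\tau))$.

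The next statement is proved in Section 3.

\begin{prop}\label{dyn}
Suppose that there is a nonempty open interval $I\subset\R$ such that, for every $\psi\in C_c^\infty(\R)$, the function $\int_0^\infty f_\psi(\tau)e^{-\sigma\tau}d\tau$ extends holomorphically from $\re\sigma>0$ to a neighborhood of $iI$. Then every $\alpha_j$ is quadratic.
\end{prop}

\noindent{\bf Proof of part (2).}
Suppose that $\zeta_F$ extends meromorphically across some point of the imaginary axis. By \eqref{taylor} with $K=1$, so does $\sum_jD_j(c\sigma,\sigma)$. The gamma factors in Lemma \ref{fe} do not depend on $j$. Hence the same is true of $\sum_jD_j(1-c\sigma,\sigma)$ and, by \eqref{cont}, of
\[
L(\sigma)=\sum_j\Sigma_j(\chi_je^{-\sigma p}).
\]
Choose $I$ so that $L$ is holomorphic near $iI$.

Let $f^*(\tau)=\sum_j\Sigma_j(\chi_j\psi(p-\tau))$. By Lemma \ref{box} and \eqref{roth}, $f^*(\tau)=O(e^{\eps\tau})$ as $\tau\to\infty$, for every $\eps>0$. As $\tau\to-\infty$ only boxes with $k\ge|\tau|/c-C$ contribute, so $f^*$ decays faster than any exponential. The same bounds justify termwise integration:
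\[
\int_\R f^*(\tau)e^{-\sigma\tau}d\tau=L(\sigma)\int_\R\psi(x)e^{\sigma x}dx\qquad(\re\sigma>0).
\]
For large $\tau$ we have $f^*(\tau)=f_\psi(\tau)$. Indeed, a point of the support of $\psi(p-\tau)$ then has $t\ge t_0+1$ if it satisfies either \eqref{lower} or $\ell\ge0$.

So $f_\psi(\tau)=O(e^{\eps\tau})$, and its Laplace transform differs from the displayed integral by an entire function. By Proposition \ref{dyn} all $\alpha_j$ are quadratic. \qed

\medskip
\noindent{\bf Proof of the corollary.}
The variables $x_3,\ldots,x_n$ contribute the factor $\zeta(s)^{n-2}$, so we may take $n=2$. Let $F=x_1^4-2x_2^4$. Roth's theorem gives $x_1^2+x_2^2\le C_\eps|F|^{1+\eps}$ on $\Z^2$. Consequently
\[
\bigl|P^{-s}-|F|^{-2s}\bigr|\le C_\eps|F|^{-2\re s-1+\eps},
\]
locally uniformly in $s$. As $\zeta_F$ converges for $\re s>1/2$, these differences have a holomorphic sum for $\re s>-1/4$. The form $F$ is even in each variable, so
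\[
Z_P(s)-\tfrac14\zeta_F(2s)+\tfrac12(1+4^{-s})\zeta(8s)
\]
is holomorphic for $\re s>-1/4$. Now apply Theorem \ref{main}. \qed

\begin{rem}
The integrality of $F$ enters the proof of the theorem only through \eqref{roth}. The theorem therefore holds for every squarefree real form of degree $d\ge3$ with $F(1,0)\ne0$ whose real roots are irrational with irrationality exponent $2$.
\end{rem}

\section{Dynamical explanation of the boundary}

It remains to prove Proposition \ref{dyn}. Its hypothesis produces a gap in the spectrum of all limits of translates of $f_\psi$, and a function with such a gap is determined by its past. For the hyperbolic flow $g_\tau$ this will force convergence to periodic orbits.

\begin{lem}\label{gap}
Let $f$ vanish on $(-\infty,0)$, be continuous on $[0,\infty)$, and be $O(e^{\eps\tau})$ for every $\eps>0$. Suppose that its Laplace transform $\mathcal F$ extends holomorphically to a neighborhood of $iI$.
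\begin{enumerate}
\item The Fourier transform $\hat h$ vanishes on $I$ if $h$ is the pointwise limit of a uniformly bounded sequence of either of the forms
\begin{align*}
&f(\tau+\tau_n), &&\tau_n\to\infty;\\
&A_n^{-1}e^{-\eps_n(\tau+\tau_n)}f(\tau+\tau_n), &&A_n\to\infty,\quad\eps_n\downarrow0.
\end{align*}
\item Let $h$ be any bounded continuous function that decays exponentially at one end of $\R$. If $\hat h$ vanishes on a nonempty open interval, then $h=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\hat q\in C_c^\infty(I)$. For $\eps>0$,
\[
\bigl((e^{-\eps\,\cdot}f)*q\bigr)(\tau)=\frac1{2\pi}\int\mathcal F(\eps+iy)\,\hat q(y)\,e^{iy\tau}dy .
\]
The right side is bounded uniformly in $\tau$ and in small $\eps$. This gives $h*q=0$ in the second case. In the first case $f$ is bounded, and we may put $\eps=0$. Then $(f*q)(\tau)\to0$ by the Riemann--Lebesgue lemma, and again $h*q=0$.

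In (2), $\hat h$ is the distributional boundary value of a function holomorphic in a strip. Such a function is zero if its boundary value vanishes on an interval \cite[\S3.1]{Ho}.
\end{proof}

We now assume the hypothesis of Proposition \ref{dyn}, with $r\ge1$. Lemma \ref{gap} applies to each $f_\psi$, restricted to $[0,\infty)$.

\medskip
\noindent{\bf Step 1: the forward orbits of the $\Lambda_j$ are bounded.}
Let $\mathcal P$ be the disjoint union over $j$ of the sets of primitive vectors of $\Lambda_j$ with $w\ne0$ and $\ell\le1$. By \eqref{lower}, $p$ is bounded below on $\mathcal P$, and only finitely many elements have $p$ below any given bound.

Let $\tau\ge0$ and $Y(g_\tau\Lambda_j)>\max(1,\kappa_j^{-2})$. By \eqref{norm}, a shortest vector of $g_\tau\Lambda_j$ is $g_\tau v$ for some $v\in\mathcal P$ with
\begin{equation}\label{short}
Y(g_\tau\Lambda_j)\le e^{-\ell(v)},\qquad|\tau-t(v)|\le-\ell(v)/2 .
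\end{equation}
It therefore suffices to show that $\ell$ is bounded below on $\mathcal P$. Suppose that it is not.

For $0<\eps\le1/(3c+\frac32)$ let
\[
A_\eps=\max_{v\in\mathcal P}e^{-\ell(v)-\eps p(v)},
\]
and let $p_\eps$ be the position of a vector attaining the maximum. The maximum exists by \eqref{norm} and \eqref{roth}. As $\eps\to0$ we have $A_\eps\to\infty$, and hence $p_\eps\to\infty$. Consider the measures
\[
\mu_\eps=A_\eps^{-1}\sum_{v\in\mathcal P}e^{-\ell(v)-\eps p(v)}\,\delta_{p(v)-p_\eps},
\]
in which every term has mass at most $1$.

A lattice in $\mathcal X$ has a bounded number of primitive vectors in a fixed disc. So a bounded number of elements of $\mathcal P$ have both $p$ and $\ell$ in given unit intervals. Summing a geometric series in $\ell$, we see that in any unit interval the terms of $\mu_\eps$ of mass at most $\eta$ have total mass at most $C\eta$. With $\eta=1$ this shows that, along some sequence $\eps\to0$, the $\mu_\eps$ converge vaguely to a positive measure $\mu$. Clearly $\mu(\{0\})\ge1$.

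Linearly independent vectors $v,v'$ of the same lattice satisfy
\[
1\le|uw'-u'w|\le2e^{(\ell+\ell')/2}\cosh(t-t').
\]
Suppose that both contribute mass at least $\eta$ to $\mu_\eps$ in a fixed compact interval. Then $\ell-\ell'$ and $t-t'$ are bounded, whereas $\ell,\ell'\to-\infty$ as $\eps\to0$. This is impossible for small $\eps$. Letting $\eta\to0$, we conclude that $\mu$ is supported on at most $r$ points.

Fix $\psi\ge0$ with $\psi(0)>0$, and write $f_\psi=f^-+f^+$ according to $\Sigma=\Sigma^-+\Sigma^+$. The vector in \eqref{short} has $p(v)\le\tau-(c+\frac12)\ell(v)$. By the definition of $A_\eps$ it satisfies $e^{-2\ell(v)/3}\le A_\eps e^{\eps\tau}$. Hence $Y(g_\tau\Lambda_j)\le C(A_\eps e^{\eps\tau})^{3/2}$ for $\tau\ge0$. The first bound of Lemma \ref{box}, with $M=1$, gives
\[
|f^+(\tau)|\le C\sum_{k\ge0}\bigl(A_\eps e^{\eps(\tau+ck)}\bigr)^{3/4}e^{-k/2}\le C(A_\eps e^{\eps\tau})^{3/4}.
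\]
Thus $A_\eps^{-1}e^{-\eps\tau}f^+(\tau)\to0$ uniformly for $\tau\ge0$. On the other hand,
\[
f^-(\tau)=\sum_{n\ge1}n^{-2}\sum_{v\in\mathcal P}\bigl(1-\chi(\ell+2\log n)\bigr)\,e^{-\ell}\,\psi(p-2c\log n-\tau).
\]
After multiplication by $A_\eps^{-1}e^{-\eps\tau}$, the $n$-th term is at most $Cn^{-2+2c\eps}\le Cn^{-4/3}$. For fixed $n$, the factor containing $\chi$ differs from $1$ only on terms whose mass in $\mu_\eps$ tends to zero uniformly.

It follows that the functions $A_\eps^{-1}e^{-\eps(\tau+p_\eps)}f_\psi(\tau+p_\eps)$, $\tau\ge-p_\eps$, are uniformly bounded and converge to
\[
h(\tau)=\sum_{n\ge1}n^{-2}\int\psi(x-2c\log n-\tau)\,d\mu(x).
\]
Here $h(0)>0$, and $h(\tau)=0$ for large $\tau$. This contradicts Lemma \ref{gap}.

\medskip
\noindent{\bf Step 2: the point masses can be recovered.}
Let $\mathcal K\subset\mathcal X$ be the closure of the union of the forward orbits of the $\Lambda_j$. By Step 1 it is compact, and $\ell\ge-C$ on all vectors off the axes in the lattices of $\mathcal K$.

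Let $S_k$ be the $k$-th term of the series \eqref{theta}. On $\mathcal K$ it vanishes for $k<-C$ and is $O(e^{-k})$ by Lemma \ref{box}. Up to an additive constant, $S_k$ is the lattice sum of a function whose gradient and radius of support are $O(e^{Ck})$. So its Lipschitz constant is $O(e^{Ck})$. These two bounds show that $\Theta_\psi$ is H\"older continuous on $\mathcal K$.

Let $\mathcal K'$ consist of the lattices whose full orbit lies in $\mathcal K$. They have no nonzero vector on the axes. We let $g_\tau$ act diagonally on $r$-tuples $\bx=(x_1,\ldots,x_r)\in(\mathcal K')^r$, and put
\[
h_{\bx,\psi}(\tau)=\sum_j\Theta_\psi(g_\tau x_j),\qquad
W_\bx(\tau)=\sum_j\ \sum_{v\in x_j,\ p(v)=\tau}e^{-\ell(v)} .
\]
We claim:
\begin{enumerate}
\item[(a)] the vectors with $\ell>L$ contribute at most $C_0e^{-L/2}$ to $W_\bx(\tau)$, where $C_0$ is independent of $\bx$, $\tau$ and $L\ge0$;
\item[(b)] the functions $h_{\bx,\psi}$, $\psi\in C_c^\infty(\R)$, determine $W_\bx$.
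\end{enumerate}

Let $0\le\delta\le1$ and $k\geq0$. The map $e^{-k/2}g_{\tau+ck}$ takes the region $|p-\tau|\le\delta$, $|\ell-k|\le1$ into a $C\delta$-neighborhood of four fixed arcs. It takes $x_j$ to a lattice whose points are at least $e^{-k/2}/C$ apart. So the points of $x_j$ in this region have total weight at most $C(\delta+e^{-k/2})$. Taking $\delta=0$ proves (a).

Now let $\psi$ be supported in $[-1,1]$ with $\psi(0)=1$, and let $\psi_\delta(x)=\psi(x/\delta)$. The $k$-th term of $h_{\bx,\psi_\delta}(\tau)$ is $O(\delta+e^{-k/2})$ by the count just made. It is also $O(\delta^{-4}e^{-k})$ by Lemma \ref{box}. Use the first bound for $k\le5\log(1/\delta)$ and the second beyond. Then the terms with $k>L$ add up to $O(e^{-L/2}+\delta\log(2/\delta))$. Letting $\delta\to0$ and then $L\to\infty$ gives $h_{\bx,\psi_\delta}(\tau)\to W_\bx(\tau)$. This proves (b).

Define $n^+(b)(u,w)=(u+bw,w)$ and $n^-(b)(u,w)=(u,w+bu)$, so that
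\begin{equation}\label{conj}
g_\tau n^\pm(b)g_{-\tau}=n^\pm(e^{\pm2\tau}b).
\end{equation}
For $b\in\R^r$ these maps act on $r$-tuples coordinatewise. If $\bx$ and $\by=n^\pm(b)\bx$ both lie in $(\mathcal K')^r$, then $h_{\bx,\psi}-h_{\by,\psi}$ decays exponentially at one end of $\R$, by H\"older continuity. Lemma \ref{gap}(2) and (b) give:
\begin{enumerate}
\item[(c)] if, for such a pair, all $\hat h_{\bx,\psi}$ and $\hat h_{\by,\psi}$ vanish on a common open interval, then $W_\bx=W_\by$.
\end{enumerate}

Let $\Omega\subset(\mathcal K')^r$ be the set of limit points of $g_\tau(\Lambda_1,\ldots,\Lambda_r)$ as $\tau\to\infty$. For $\bx\in\Omega$, Lemma \ref{gap}(1) shows that all $\hat h_{\bx,\psi}$ vanish on $I$.

\medskip
\noindent{\bf Step 3: some point of $\Omega$ has periodic coordinates.}
Let $\mathcal M\subset\Omega$ be a minimal nonempty closed invariant set. On a small open subset of $\mathcal M$ we can label the nonzero vectors of the $r$ lattices continuously. Each label $v$ then defines continuous functions $p_v$ and $\ell_v$. By Baire's theorem there is a point $\bx^0$ of this subset that lies on the boundary of none of the countably many closed sets $\{p_v=p_{v'}\}$.

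Fix a label $v$ and choose $L\ge0$ with $C_0e^{-L/2}<e^{-\ell_v(\bx^0)}$. Near $\bx^0$, only finitely many labels $v'$ ever satisfy $\ell_{v'}\le L$ and $|p_{v'}-p_v(\bx^0)|\le1$. Let $O$ be a small neighborhood of $\bx^0$ in $\mathcal M$. By the choice of $\bx^0$, each of these labels satisfies either $p_{v'}=p_v$ on $O$ or $p_{v'}(O)\cap p_v(O)=\emptyset$.

Suppose that $\bx,\by\in O$ and $W_\bx=W_\by$. Then $W_\by(p_v(\bx))>C_0e^{-L/2}$. By (a), some $v'$ with $\ell_{v'}(\by)\le L$ has $p_{v'}(\by)=p_v(\bx)$. The first alternative must hold for this $v'$, and so
\begin{equation}\label{same}
p_v(\by)=p_v(\bx).
\end{equation}
We shrink $O$ so that this conclusion holds for one label in each of the $r$ lattices.

We claim that $\bx\in\mathcal M$ and $\by=n^\pm(b)\bx\in\mathcal M$ imply $b=0$. By (c), $W_{g_\tau\bx}=W_{g_\tau\by}$ for all $\tau$. Every half-orbit is dense in $\mathcal M$. After flowing in the direction that contracts $b$, we may therefore assume that $\bx,\by\in O$ and that $b$ is as small as we like. Both coefficients in \eqref{pos} are nonzero, so a small nonzero $b_j$ changes the position of the chosen vector of $x_j$. Hence \eqref{same} forces $b=0$.

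Next we use the usual construction of asymptotic pairs. An element of $SL_2(\R)^r$ near the identity can be written as $\gamma=n^-(a)(g_{\delta_1},\ldots,g_{\delta_r})n^+(b)$, with small $a$, $\delta$ and $b$. If $\gamma$ is close enough to the identity and $\bx,\gamma\bx\in\mathcal M$, then $a=b=0$. For otherwise there is a sequence of such pairs with $\gamma\to1$ and, say, $b\ne0$. Flow each pair forward until $|b|=1$. By \eqref{conj} this decreases $a$ and does not change $\delta$. A limit pair contradicts the claim. The case $a\ne0$ is symmetric.

Finally let $\bx\in\mathcal M$. There are arbitrarily large $\tau$ for which $g_\tau\bx$ is arbitrarily close to $\bx$. By the last paragraph, $g_\tau x_j=g_{\delta_j}x_j$ with small $\delta_j$. So each $x_j$ is periodic.

\medskip
\noindent{\bf Step 4: the orbits converge to the periodic ones.}
Let $\mathcal C_j$ be the orbit of the lattice $x_j$ just found, let $T_j$ be its period, and put $\T=\prod_j\mathcal C_j$. Then $\T\subset(\mathcal K')^r$, and $\T$ meets $\Omega$. By \eqref{conj} each $\mathcal C_j$ is a hyperbolic closed orbit. The stable manifold theorem gives a compact neighborhood $N$ of $\T$ with the following property. A point whose backward orbit stays in $N$ lies in $n^+(\R^r)\T$, and a point whose forward orbit stays in $N$ lies in $n^-(\R^r)\T$.

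Suppose that the orbit of $(\Lambda_1,\ldots,\Lambda_r)$ leaves $N$ at arbitrarily late times. It also comes arbitrarily close to $\T$, so it contains arbitrarily long segments in $N$ that end on $\partial N$. A limit of their end points is a point $\bx\in\Omega\cap\partial N$ whose backward orbit stays in $N$. Thus $\bx=n^+(b)\by$ with $\by\in\T$ and $b\ne0$. The distributions $\hat h_{\by,\psi}$ are supported in the discrete set $\bigcup_j(2\pi/T_j)\Z$. Applying (c) to a subinterval of $I$, we get $W_\bx=W_\by$.

Choose $j$ with $b_j\ne0$ and a nonzero $v\in y_j$, and put $T=T_j$. The vectors
\[
v_k=n^+(b_j)g_{kT}v=g_{kT}\,n^+(e^{-2kT}b_j)v
\]
belong to $x_j$. As $k\to\infty$ their weights tend to $e^{-\ell(v)}$, and by \eqref{pos}
\[
p(v_k)=p(v)-kT+\eta_k,\qquad\eta_k\sim\beta e^{-2kT},\quad\beta\ne0 .
\]
By (a) and $W_\bx=W_\by$, there is an $L$ such that, for large $k$, each $p(v_k)$ is the position of a vector of some $y_i$ with $\ell\le L$. These positions form finitely many cosets of the groups $T_i\Z$.

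Color $k$ by a coset containing $p(v_k)$. By van der Waerden's theorem there are monochromatic triples $k$, $k+m$, $k+2m$ with $k$ arbitrarily large and $m\ge1$ bounded. For such a triple
\[
\eta_k-2\eta_{k+m}+\eta_{k+2m}\in T_i\Z .
\]
But the left side is asymptotic to $\beta e^{-2kT}(1-e^{-2mT})^2$, which is nonzero and tends to zero. This is a contradiction.

So the orbit eventually stays in $N$, and $\Lambda_j=n^-(a_j)y_j$ with $y_j\in\mathcal C_j$. The map $n^-(a_j)$ does not change $u$-coordinates, and those of $\Lambda_j$ form the group $\kappa_j(\Z+\alpha_j\Z)$. Hence
\[
e^{T_j}(\Z+\alpha_j\Z)=\Z+\alpha_j\Z .
\]
Write $e^{T_j}=m+n\alpha_j$ with $m,n\in\Z$. Then $n\ne0$, since multiplication by an integer $m>1$ is not onto. Now $(m+n\alpha_j)\alpha_j\in\Z+\alpha_j\Z$ shows that $\alpha_j$ is quadratic. This proves Proposition \ref{dyn}, and with it Theorem \ref{main}. \qed

\section{Examples}

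\begin{ex}
Let $F=x^3-2y^3$. Its only real root is cubic, so $\re s=0$ is the natural boundary of $\zeta_F$. This limits the precision with which the solutions of Thue's inequality can be counted, even after smoothing. Put $\vartheta(X)=\sum e^{-|F(x,y)|/X}$, summed over $\Z^2\setminus0$. Then
\[
\Gamma(s)\zeta_F(s)=\int_0^\infty\vartheta(X)X^{-s-1}dX .
\]
Consequently no finite linear combination of functions $X^\beta(\log X)^k$, with $\beta\in\C$ and $k\in\Z_{\ge0}$, approximates $\vartheta(X)$ with error $O(X^{-\delta})$ for any $\delta>0$.
\end{ex}

\begin{ex}
Compare $F_1=x^4-2y^4$ with $F_2=x^4-4y^4$. The substitution $y\mapsto2^{1/4}y$ takes the first form to the second. They have the same Newton polygon and the same Bernstein--Sato polynomial. The real roots of $F_2$ are $\pm\sqrt2$, so $\zeta_{F_2}$ is meromorphic on $\C$, whereas $\zeta_{F_1}$ has a natural boundary. Thus no invariant of the form under $GL_2(\R)$ can decide whether the series continues.
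\end{ex}

\begin{ex}
Let $F=(x^2-2y^2)(x^3-3xy^2-y^3)$. All five roots are real; two are quadratic and three are cubic. By the proof of part (1), the sectors around $\pm\sqrt2$ contribute meromorphic functions. The other three sectors contribute functions that are singular along the imaginary axis, and part (2) shows that their singularities cannot cancel on any segment of it. This rests on Lemma \ref{fe}, after which all roots contribute point masses of the same sign.
\end{ex}

\end{document}
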